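\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rema}[theorem]{Remark}
\numberwithin{equation}{section}

\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\1{\mathbf{1}}
\def\Aa{\mathcal{A}}
\def\Ee{\mathcal{E}}
\def\Hh{\mathcal{H}}
\def\Kk{\mathcal{K}}
\def\Ll{\mathcal{L}}
\def\Mm{\mathcal{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title[Integer-valued heights, the SHE and the GFF]{The stochastic heat equation and the Gaussian free field as limits of integer-valued height functions}
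\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider integer-valued height functions on $\Z^2$ whose potential has second derivative between two positive constants. At high temperature and at every slope, we prove that the stationary Glauber dynamics converges to a non-degenerate additive stochastic heat equation. In particular, the height function converges to a Gaussian free field.

For any convex potential, in any dimension and at any temperature, we prove that the time increments of the dynamics converge to those of a possibly degenerate stochastic heat equation. The proofs combine a Perron--Frobenius argument for a Hodge Laplacian on configuration space with a short renormalisation argument.
\end{abstract}

\maketitle

\section{Introduction}

We prove that the stochastic heat equation (SHE) and the Gaussian free field (GFF) are the scaling limits of a large class of integer-valued random surfaces. No exact solution and no reflection positivity is used.

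Characterisations of the GFF \cite{BePR,AP,AW} are largely motivated by its conjectured universality among discrete height functions. Aru and Woessner \cite{AW} identify a field as the GFF by showing that a resampling dynamics which preserves it converges to the SHE. They assume that conditional means are exactly harmonic, so the drift of their dynamics is linear. For integer-valued heights the drift is non-linear, and at low temperature the conclusion can be false. We show that the passage from the dynamics to the field can nevertheless be carried out for the lattice models themselves.

\subsection{The case of high temperature in two dimensions}

Let $V:\R\to\R$ be even, convex and non-constant, let $\beta>0$, and consider the formal Hamiltonian
\[
H(h)=\beta\sum_{\{x,y\}:\,x\sim y}V\big(h(x)-h(y)\big),\qquad h:\Z^d\to\Z .
\]
Let $\Omega$ be the set of such $h$ modulo additive constants. A \emph{gradient Gibbs measure} is a probability measure on $\Omega$ under which the heights in any finite set, given all the others, have law proportional to $e^{-H}$. The word \emph{ergodic} refers to the translations $\tau_xh=h(x+\cdot)$. A measure has \emph{slope} $u$ if $\E[h(x)-h(0)]=u\cdot x$ for all $x$.

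Sheffield \cite[Chapters 6, 8 and 9]{She} proved that, for $d=2$ and every $u\in\R^2$, there is exactly one ergodic gradient Gibbs measure of slope $u$ with finite specific free energy. We call it $\mu_u$. Finite mean energy per edge implies finite specific free energy.

Write $h^{\pm x}=h\pm\1_{\{x\}}$.

\begin{defi}[Glauber dynamics]\label{def:dyn}
Let $\vartheta:\R\to(0,\infty)$ be bounded and non-increasing, with $\vartheta(-E)=e^{E}\vartheta(E)$. In the Glauber dynamics, $h$ jumps to $h^{+x}$ and to $h^{-x}$ at the respective rates
\[
a_x(h)=\vartheta\big(H(h^{+x})-H(h)\big),\qquad b_x(h)=\vartheta\big(H(h^{-x})-H(h)\big).
\]
Given a gradient Gibbs measure, $(h_t)_{t\in\R}$ denotes the corresponding stationary process.
\end{defi}

The usual choices are $\vartheta(E)=\min(1,e^{-E})$ and $\vartheta(E)=(1+e^E)^{-1}$. For $f\in L^2(\R^d)$ we set
\[
f_N(x)=N^{d/2-1}\int_{(x+[0,1)^d)/N}f,\qquad x\in\Z^d .
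\]
Given $m\ge0$ and a non-negative definite matrix $D$, put $\Aa=\dv(D\nabla)$. The SHE is
\begin{equation}\label{eq:SHE}
\partial_tX=\Aa X+\sqrt{2m}\,\dot W,
\end{equation}
where $\dot W$ is space-time white noise. If $d=2$ and $D$ is positive definite, its stationary solution is defined on test functions of integral zero by
\begin{equation}\label{eq:stat}
(X_t,f)=\sqrt{2m}\int_{-\infty}^t\big(e^{(t-r)\Aa}f,dW_r\big).
\end{equation}
At each fixed time this is the whole-plane GFF with covariance $m(-\Aa)^{-1}$.

\begin{theorem}\label{thm:main}
Let $d=2$, and let $V$ be even and $C^2$ with $0<\lambda\le V''\le\Lambda<\infty$. There is $\beta_0=\beta_0(\lambda,\Lambda)>0$ such that the following holds for all $\beta\le\beta_0$, all slopes $u\in\R^2$ and all $\vartheta$. Let $(h_t)$ be the stationary Glauber dynamics of $\mu_u$, and put
\[
(X^N_t,f)=\sum_xf_N(x)\big(h_{N^2t}(x)-u\cdot x\big),\qquad f\in C_c^\infty(\R^2),\quad \int f=0 .
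\]
Then there are $m>0$ and a positive definite matrix $D$ such that $X^N$ converges in law to the stationary solution \eqref{eq:stat}. The convergence holds in the Skorokhod space, jointly for any finite family of test functions.

In particular, under $\mu_u$ the centred height function converges to the GFF with covariance $m(-\Aa)^{-1}$, in law and with all moments.
\end{theorem}

\begin{rema}
For real-valued heights with the same potentials, the GFF limit is due to Naddaf and Spencer \cite{NS}, and the SHE limit of the Langevin dynamics to Giacomin, Olla and Spohn \cite{GOS}. Theorem \ref{thm:main} is the integer-valued counterpart of both results. Some restriction on $\beta$ is necessary, since at zero slope and low temperature the heights are localised.

For integer-valued heights, delocalisation at high temperature goes back to Fr\"ohlich and Spencer \cite{FS}; see \cite{OS} for non-zero slopes. The closest earlier scaling limit is that of Bauerschmidt, Park and Rodriguez \cite{BPR}, who obtained the GFF for quadratic interactions at high temperature and zero slope. GFF limits are also known for dimers and their perturbations \cite{Ken,GMT,LL}, and for six-vertex and Lipschitz models at zero slope \cite{DKLM,ADHLM,OAI}. All these results are static.

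The dynamical statement is a classical prediction; see \cite{CW,Spo} and the survey \cite{Ton}. Rigorous results for discrete two-dimensional surfaces include a hydrodynamic limit for a special dynamics of lozenge tilings \cite{LT}, mixing time estimates such as \cite{AT}, and the spectral gap of a hierarchical model \cite{BB}. To our knowledge, the SHE limit in Theorem \ref{thm:main} is new even for $V(t)=t^2$ and $u=0$.
\end{rema}

\subsection{The case of arbitrary temperature and dimension}

The existence and the form of the dynamical limit do not require high temperature. Note that $h_t(x)-h_0(x)$, the net number of upward jumps at $x$, does not depend on the additive constant.

\begin{theorem}\label{thm:gen}
Let $d\ge1$ and $\beta>0$, and let $V$ be even, convex and non-constant. Let $\mu$ be any ergodic gradient Gibbs measure and $(h_t)$ its stationary Glauber dynamics. There are $m\ge0$ and a non-negative definite matrix $D$ such that
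\begin{equation}\label{eq:incr}
\sum_xf_N(x)\big(h_{N^2t}(x)-h_0(x)\big)\ \longrightarrow\ \sqrt{2m}\int_{\R}\big(\1_{r<t}\,e^{(t-r)\Aa}f-\1_{r<0}\,e^{-r\Aa}f,\ dW_r\big)
\end{equation}
in law as $N\to\infty$. The convergence holds in the Skorokhod space, jointly for any finite family of $f\in C_c^\infty(\R^d)$.
\end{theorem}

\begin{rema}
The right-hand side of \eqref{eq:incr} is the equilibrium increment of \eqref{eq:SHE}, and it makes sense for degenerate $D$ too. So on the diffusive scale a convex height function in equilibrium either does not move ($m=0$) or follows a linear SHE. The first case occurs whenever the static fluctuations vanish on this scale, as they do at zero slope and low temperature.

We prove $m>0$ only in the setting of Theorem \ref{thm:main}. We do not prove it throughout the rough phase, nor for the solid-on-solid potential $V(t)=|t|$.
\end{rema}

\noindent The argument has three parts.
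\begin{itemize}
\item The discrete gradient intertwines the generator with a Hodge Laplacian $Q$ acting on $1$-forms on configuration space. With the right weights, convexity of $V$ makes all off-diagonal entries of $Q$ non-positive. Hence there is at most one stationary harmonic form up to a constant factor (Proposition \ref{prop:PF}).
\item Perturbation theory around this form produces $\Aa$, and the martingale central limit theorem gives Theorem \ref{thm:gen}.
\item For Theorem \ref{thm:main} we must also show that the limit is non-degenerate and that the field forgets its initial condition in time $O(N^2)$. We add white noise of growing variance to the heights. The effective Hamiltonian then becomes invariant under \emph{real} vertical shifts at a polynomial rate, uniformly in the field (Proposition \ref{prop:RG}).
\end{itemize}

Several ideas are borrowed. The operator $Q$ is a discrete version of the Helffer--Sj\"ostrand operator \cite{HS} used in \cite{NS,GOS}, and discrete Bochner formulas appear in \cite{For,BCDP}. Proposition \ref{prop:PF} plays the role of Varadhan's description of closed forms \cite{Var}, but needs no spectral gap. Lemma \ref{lem:pert} is in the spirit of \cite{KV}. Smoothing by white noise, and its use for Poincar\'e inequalities, come from the Polchinski flow and from stochastic localisation \cite{BBD,CE}. The contraction of the part of a function that oscillates under vertical shifts is the mechanism behind \cite{FS,DH,BPR}. Here it is implemented through Hessian bounds, with no cluster expansion and no large-field estimate.

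\section{The case of arbitrary temperature}\label{sec:gen}

This section proves Theorem \ref{thm:gen}. After the preliminaries in Section \ref{sec:prelim}, we construct $Q$ and study its kernel in Section \ref{sec:Q}. Section \ref{sec:lap} identifies its behaviour on large scales, and Section \ref{sec:mart} treats the martingales and concludes. Throughout, $\E$ refers to $\mu$ or to the stationary dynamics.

\subsection{Preliminaries}\label{sec:prelim}

A function on $\Omega$ is \emph{local} if it is bounded and depends on finitely many height differences. It is \emph{quasilocal} if its uniform distance to the local functions depending only on $[-r,r]^d$ decays faster than any power of $r$.

We use the following standard facts about jump dynamics with bounded rates of finite range. They follow from the graphical construction; compare \cite[Sections I.3 and IV.4]{Lig}. The dynamics exists, and its semigroup preserves quasilocal functions, locally uniformly in time. If the generator is symmetric on local functions with respect to a finite measure, then this measure is reversible and the local functions are a core in $L^2$.

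Let $L$ and $S_t$ be the generator and the semigroup of the Glauber dynamics. The Gibbs property and detailed balance give
\begin{equation}\label{eq:DB}
\E[a_x(h)F(h^{+x})]=\E[b_x(h)F(h)].
\end{equation}
In particular, modifying finitely many heights preserves null sets. Since $V$ is convex and $\vartheta$ is non-increasing, for $y\ne x$ we have
\begin{equation}\label{eq:attr}
a_y(h^{+x})\ge a_y(h),\qquad b_y(h^{+x})\le b_y(h),
\end{equation}
with equality unless $y\sim x$.

A \emph{$1$-form} is a family $\omega=(\omega_x)_{x\in\Z^d}$ of functions on $\Omega$. It is local if its components are local and only finitely many are non-zero. Let $\Hh$ be the Hilbert space of $1$-forms with norm $\|\omega\|^2=\sum_x\E[a_x|\omega_x|^2]$. Put
\[
\nabla_xF(h)=F(h^{+x})-F(h),\qquad
\delta\omega(h)=\sum_x\big(b_x(h)\omega_x(h^{-x})-a_x(h)\omega_x(h)\big).
\]
By \eqref{eq:DB}, $\delta$ is the adjoint of $\nabla$. We have $L=-\delta\nabla$, and the Dirichlet form is $\Ee(F)=\|\nabla F\|^2$.

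\subsection{The Hodge Laplacian and its kernel}\label{sec:Q}

For $x\ne y$, writing $g=h^{+x+y}$, define
\begin{align*}
\curl_{xy}\omega(h)&=\omega_x(h)+\omega_y(h^{+x})-\omega_y(h)-\omega_x(h^{+y}),\\
W_{xy}(h)&=\max\big\{a_x(h)a_y(h),\ e^{H(h)-H(g)}b_x(g)b_y(g)\big\}.
\end{align*}
On local $1$-forms, let $Q$ be the symmetric operator given by
\begin{equation}\label{eq:Qform}
\langle\omega,Q\omega\rangle=\E|\delta\omega|^2+\sum_{\{x,y\}}\E\big[W_{xy}|\curl_{xy}\omega|^2\big]\ \ge0 .
\end{equation}
To write it out, set for $y\ne x$
\[
p_{xy}(h)=\frac{W_{xy}(h)}{a_x(h)},\qquad q_{xy}(h)=\frac{e^{H(h)-H(h^{-y})}\,W_{xy}(h^{-y})}{a_x(h)} .
\]
Detailed balance gives $e^{H(h)-H(g)}b_y(g)b_x(h^{+x})=a_x(h)a_y(h^{+x})$. So \eqref{eq:attr} implies $W_{xy}(h)\le a_x(h)a_y(h^{+x})$, and likewise with $x$ and $y$ exchanged. Together with the definition of $W_{xy}$, this yields
\begin{equation}\label{eq:pq}
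a_y(h)\le p_{xy}(h)\le a_y(h^{+x}),\qquad b_y(h^{+x})\le q_{xy}(h)\le b_y(h).
\end{equation}
Finally, put $p_{xx}(h)=a_x(h^{+x})$ and $q_{xx}(h)=b_x(h)$.

\begin{lemma}\label{lem:Q}
We have $(Q\omega)_x=-\Ll_x\omega_x+\kappa_x\omega_x-\sum_{y\sim x}T_{xy}\omega_y$, where, with $p$ and $q$ evaluated at $h$,
\begin{align*}
\Ll_xF(h)&=\sum_y\Big(p_{xy}\big(F(h^{+y})-F(h)\big)+q_{xy}\big(F(h^{-y})-F(h)\big)\Big),\\
\kappa_x(h)&=a_x(h)+b_x(h^{+x})-p_{xx}-q_{xx},\\
T_{xy}F(h)&=\big(a_y(h^{+x})-p_{xy}\big)F(h^{+x})+\big(p_{xy}-a_y(h)\big)F(h)\\
&\quad+\big(q_{xy}-b_y(h^{+x})\big)F(h^{+x-y})+\big(b_y(h)-q_{xy}\big)F(h^{-y}).
\end{align*}
The four coefficients of $T_{xy}$ are non-negative, and $Q$ is essentially self-adjoint on $\Hh$.
\end{lemma}

\begin{proof}
From \eqref{eq:Qform} we get
\begin{equation}\label{eq:Qop}
(Q\omega)_x(h)=\nabla_x\delta\omega(h)+\sum_{y\ne x}\big(p_{xy}\curl_{xy}\omega(h)-q_{xy}\curl_{xy}\omega(h^{-y})\big),
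\end{equation}
where
\[
\nabla_x\delta\omega(h)=\sum_y\Big(b_y(h^{+x})\omega_y(h^{+x-y})-a_y(h^{+x})\omega_y(h^{+x})-b_y(h)\omega_y(h^{-y})+a_y(h)\omega_y(h)\Big).
\]
Collecting terms gives the formula. By \eqref{eq:pq} the coefficients of $T_{xy}$ are non-negative, and they vanish unless $y\sim x$.

Since $Q$ is symmetric, so are its diagonal blocks and its off-diagonal part $T=(T_{xy})$. The kernel of $T$ is symmetric with bounded row sums, so $T$ is bounded by the Schur test. The operator $\Ll_x$ has bounded rates of finite range and is symmetric for the measure $a_x\mu$. It is therefore essentially self-adjoint on local functions. As $\kappa_x$ is bounded, the last claim follows.
\end{proof}

Let $Y(h)=\sum_xg(x)h(x)$ with $g$ finitely supported. Then $LY$ is local and $S_tY=Y+\int_0^tS_rLY\,dr$, so $S_tY-Y$ is quasilocal. Hence $\nabla S_tY$ is in the domain of $Q$. Gradients have zero curl, so \eqref{eq:Qop} gives $\frac{d}{dt}\nabla S_tY=-Q\nabla S_tY$. That is,
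\begin{equation}\label{eq:inter}
\nabla S_tY=e^{-tQ}\nabla Y .
\end{equation}

Let $\Kk=L^2(a_0\mu)$. For $g\in\ell^2(\Z^d)$ and $\psi\in\Kk$, let $g\otimes\psi$ be the form with components $g(x)\psi(\tau_xh)$. This identifies $\Hh$ with $\ell^2(\Z^d)\otimes\Kk$, and $\nabla Y=g\otimes1$. Under the Fourier transform in $x$, the operator $Q$ becomes a family of operators on $\Kk$,
\[
Q_k=-\Ll_0+\kappa_0-\sum_{z\sim0}e^{ik\cdot z}\,T_z,\qquad T_z\psi=T_{0z}(\psi\circ\tau_z),\qquad k\in[-\pi,\pi]^d .
\]
Since $Q\ge0$, we have $Q_k\ge0$ for almost every $k$, and then for every $k$ by continuity.

\begin{prop}[Uniqueness of the harmonic form]\label{prop:PF}
The kernel of $Q_0$ has dimension at most one.
\end{prop}

\begin{proof}
Let $\psi\in\ker Q_0$ be real. Replacing $\psi$ by $|\psi|$ does not increase the quadratic form of $Q_0$, because $\Ll_0$ is a Markov generator and the $T_z$ preserve positivity. As $Q_0\ge0$, it follows that $|\psi|$ and $\psi^+$ lie in the kernel. It is thus enough to show that a non-negative $\psi\in\ker Q_0$ is either zero or almost surely positive. Indeed, every non-zero real element of the kernel then has a strict sign, and two such elements cannot be orthogonal.

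Let $Z=\{\psi=0\}$. For $\gamma>\|\kappa_0\|_\infty$ we have
\begin{equation}\label{eq:PF}
\psi=(\gamma-\Ll_0)^{-1}\Big((\gamma-\kappa_0)\psi+\sum_zT_z\psi\Big),
\end{equation}
and all terms are non-negative. Pairing with $\1_Z$ gives $\langle e^{t\Ll_0}\1_Z,\psi\rangle=0$ for all $t$. So $e^{t\Ll_0}\1_Z\le\1_Z$, and equality holds because both sides have the same integral. Thus $\1_Z$ has zero Dirichlet energy. All the rates $p_{0y},q_{0y}$ are positive, so $Z$ is invariant under finite modifications, up to null sets.

Pairing \eqref{eq:PF} with $\1_Z$ again now shows that $T_z\psi=0$ on $Z$. The coefficients of $T_{0z}$ add up to
\[
a_z(h^{+0})-a_z(h)+b_z(h)-b_z(h^{+0}).
\]
This is positive for some configuration near the origin. Otherwise $a_z$ and $b_z$, and hence $H(h^{+z})-H(h)$, would not depend on $h(0)$, and $V$ would be affine on $\Z$. Any $h\in Z$ can be modified to contain that configuration. Therefore $\tau_zh\in Z$ for almost every $h\in Z$ and every $z\sim0$. By ergodicity, $\mu(Z)\in\{0,1\}$.
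\end{proof}

\subsection{An approximation of $\Aa$}\label{sec:lap}

Let $\omega^*\in\Kk$ be the orthogonal projection of the constant $1$ onto $\ker Q_0$, and define
\[
m=\|\omega^*\|_\Kk^2 .
\]
The matrix $D$ comes from the next lemma, which is proved in Appendix \ref{app:pert}.

\begin{lemma}\label{lem:pert}
There is a non-negative definite matrix $D$ such that, for all $\xi\in\R^d$ and $t>0$,
\[
e^{-tN^2Q_{\xi/N}}1\longrightarrow e^{-t\,\xi\cdot D\xi}\,\omega^*\qquad\text{in }\Kk .
\]
\end{lemma}

Let $f\in L^2(\R^d)$. The functions $N^{1-d/2}\widehat{f_N}(\xi/N)\1_{[-\pi N,\pi N]^d}(\xi)$ converge to $\hat f$ in $L^2$. So Plancherel's identity, Lemma \ref{lem:pert} and dominated convergence give, for each $t>0$,
\begin{equation}\label{eq:hom}
N\,\big\|e^{-tN^2Q}(f_N\otimes1)-(e^{t\Aa}f)_N\otimes\omega^*\big\|\longrightarrow0 .
\end{equation}
The left-hand side is bounded uniformly in $t$ and $N$, since $\|f_N\|_{\ell^2}\le N^{-1}\|f\|_{L^2}$.

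\subsection{The martingales and their convergence}\label{sec:mart}

Let $J_x^+$ and $J_x^-$ be the compensated counting processes of the upward and downward jumps at $x$. For $\Phi\in L^2(\R;\Hh)$ put
\[
\Mm(\Phi)=\sum_x\int_\R\Big(\Phi_{r,x}(h_{r-})\,dJ_x^+(r)-\Phi_{r,x}(h_{r-}^{-x})\,dJ_x^-(r)\Big).
\]
By \eqref{eq:DB},
\begin{equation}\label{eq:iso}
\E[\Mm(\Phi)^2]=2\int_\R\|\Phi_r\|^2\,dr .
\end{equation}

\begin{lemma}\label{lem:CLT}
Let $v\in L^2(\R\times\R^d)$ and $\psi\in\Kk$ be real, and let $\Phi^N_r=v(r/N^2,\cdot)_N\otimes\psi$. Then $\Mm(\Phi^N)$ converges in law to a centred Gaussian of variance $2\|\psi\|_\Kk^2\|v\|_{L^2}^2$.
\end{lemma}

\begin{proof}
By \eqref{eq:iso} we may assume that $\psi$ is local and that $v$ is continuous with compact support. Then $\Mm(\Phi^N)$ is the terminal value of a martingale whose jumps are $O(N^{-1-d/2})$. Its predictable quadratic variation is
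\[
\int_\R N^2\sum_x|v(r,\cdot)_N(x)|^2\,G(\tau_xh_{N^2r})\,dr,\qquad G(h)=a_0(h)\psi(h)^2+b_0(h)\psi(h^{-0})^2 .
\]
We have $\E G=2\|\psi\|^2_\Kk$. By the spatial ergodic theorem, for each $r$ the integrand converges in $L^1$ to $2\|\psi\|_\Kk^2\|v(r,\cdot)\|^2$, and it is uniformly bounded. A martingale with uniformly vanishing jumps, whose bracket converges to a deterministic continuous limit, is asymptotically Gaussian \cite[Theorem 7.1.4]{EK}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gen}]
Let $Y_N(h)=\sum_xf_N(x)h(x)$, $t\ge0$ and $T>0$. Dynkin's formula and \eqref{eq:inter} give
\begin{equation}\label{eq:dec}
Y_N(h_{N^2t})=S_{N^2(t+T)}Y_N(h_{-N^2T})+\Mm\Big(\1_{-N^2T<r<N^2t}\ e^{-(N^2t-r)Q}(f_N\otimes1)\Big).
\end{equation}
By \eqref{eq:hom} and \eqref{eq:iso}, up to an error vanishing in $L^2$ the last term is of the form treated in Lemma \ref{lem:CLT}, with $\psi=\omega^*$. Applying that lemma to linear combinations, we see that it converges, jointly for finitely many pairs $(t,f)$, to
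\begin{equation}\label{eq:trunc}
\sqrt{2m}\int_{-T}^t\big(e^{(t-r)\Aa}f,dW_r\big).
\end{equation}
Next, $|\E[F\,LY_N]|\le\|\nabla Y_N\|\,\Ee(F)^{1/2}$ for local $F$. The spectral theorem then gives $\|S_rLY_N\|_2^2\le\|\nabla Y_N\|^2/r\le C/(N^2r)$. Hence
\[
\big\|S_{N^2(t+T)}Y_N-S_{N^2T}Y_N\big\|_2\le Ct\,T^{-1/2}.
\]
Subtract \eqref{eq:dec} at time $0$ from \eqref{eq:dec} at time $t$, and let $N\to\infty$ and then $T\to\infty$. This proves \eqref{eq:incr} in the sense of finite-dimensional distributions.

For tightness, apply Dynkin's formula to $Y_N$ forwards and backwards in time on a bounded interval. By reversibility the drifts cancel, and $Y_N(h_{N^2t})-Y_N(h_0)$ is half the difference of a forward and a backward martingale increment. Both martingales have uniformly vanishing jumps, and their brackets grow at a rate bounded by a constant. They are therefore tight, with continuous limits.
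\end{proof}

\section{The case of high temperature}\label{sec:high}

From now on $d=2$ and $\lambda\le V''\le\Lambda$. In Section \ref{sec:red} we reduce Theorem \ref{thm:main} to estimates on $\mu_u$. Section \ref{sec:smooth} introduces the effective Hamiltonians, and Sections \ref{sec:first} and \ref{sec:step} control them. Section \ref{sec:concl} deduces the estimates.

\subsection{Static estimates and proof of Theorem \ref{thm:main}}\label{sec:red}

\begin{prop}\label{prop:static}
There is $\beta_0(\lambda,\Lambda)>0$ such that the following holds for $\beta\le\beta_0$ and $u\in\R^2$. Let $f\in C_c^\infty(\R^2)$ be non-zero with $\int f=0$, and let $Y_N=\sum_xf_N(x)(h(x)-u\cdot x)$. There are $c,C>0$ such that, under $\mu_u$ and for all large $N$:
\begin{itemize}
\item[(i)] $\E e^{tY_N}\le e^{Ct^2}$ for all $t\in\R$, and $\E Y_N^2\ge c$;
\item[(ii)] for all $R\ge1$ and all local $F$,
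\[
|\Cov(Y_N,F)|\le CRN\,\Ee(F)^{1/2}+CR^{-1/2}\Var(F)^{1/2}.
\]
\end{itemize}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since local functions are a core, (ii) extends to the domain of $\Ee$. Take $F=S_{2N^2T}Y_N$ with $T\ge1$. Then $\Var(F)\le C$, and $\Ee(F)\le C/(N^2T)$ by the spectral theorem. As $\E Y_N=0$, the choice $R=T^{1/3}$ gives
\[
\|S_{N^2T}Y_N\|_2^2=\Cov(Y_N,F)\le CT^{-1/6}.
\]
So the first term on the right of \eqref{eq:dec} is small for large $T$, uniformly in $N$. Together with \eqref{eq:iso} and \eqref{eq:hom}, this shows that
\[
\lim_{N\to\infty}\E Y_N^2=\lim_{T\to\infty}2m\int_0^T\|e^{r\Aa}f\|_{L^2}^2\,dr .
\]
By (i) this limit is positive, so $m>0$. It is also finite, so $\int|\hat f(\xi)|^2/(\xi\cdot D\xi)\,d\xi<\infty$ for every admissible $f$. This forces $D$ to be positive definite.

Letting $N\to\infty$ and then $T\to\infty$ in \eqref{eq:dec} and \eqref{eq:trunc} gives the convergence of finite-dimensional distributions to \eqref{eq:stat}. Tightness follows from Theorem \ref{thm:gen}, and convergence of moments from (i).
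\end{proof}

\subsection{Smoothing by white noise}\label{sec:smooth}

We work on the torus $\T=(\Z/n\Z)^2$ with $n\ge3$. All estimates are uniform in $n$ and $u$. We write $|x-z|$ for the graph distance, $\Delta$ for the graph Laplacian, so that $0\le-\Delta\le8$, and $|\cdot|_p$ for the norm of $\ell^p(\T)$. The gradient of a function on $\R^\T$ is denoted by $\partial$.

Let $\bar u_i=\lfloor nu_i\rfloor/n$, and consider the functions $h:\Z^2\to\Z$ for which $h(x)-\bar u\cdot x$ is $n$-periodic. Put
\[
\eta=(100\Lambda\beta)^{1/2},\qquad \varphi_x=\eta\,(h(x)-\bar u\cdot x),\quad x\in\T .
\]
Each $\varphi_x$ ranges over a translate of $\eta\Z$. The energy $H(\varphi)$ of one period is a sum over edges of functions of $\varphi_x-\varphi_{x'}$. Their second derivatives lie in $[c_*,1/100]$, where $c_*=\lambda/(100\Lambda)$. Let $\mu^n$ be the probability measure proportional to $e^{-H}$ on configurations modulo $\eta\Z\1$. High temperature now means that the spacing $\eta$ is small. Until the end of Section \ref{sec:step}, constants depend only on $c_*$.

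For $j\ge0$ let $s_j=4^j$, and define the effective Hamiltonian $H_j$ on $\R^\T$ by
\[
e^{-H_j(y)}=(2\pi s_j)^{-n^2/2}\sum_\varphi\exp\Big(-H(\varphi)-\frac{|y-\varphi|_2^2}{2s_j}\Big).
\]
The sum runs over all configurations, without taking the quotient. Thus $H_j(y+\eta\1)=H_j(y)$. Let $\nu_j^y$ be the probability measure on $\varphi$ proportional to the summand. Let $\bar\varphi_j(y)$ be its mean and $s_j\Gamma_j(y)$ its covariance matrix. Differentiating, we find
\begin{equation}\label{eq:tweedie}
\bar\varphi_j(y)=y-s_j\partial H_j(y),\qquad \Gamma_j=\partial\bar\varphi_j=I-s_j\Hess H_j .
\end{equation}
We split off the row sums of the Hessian:
\[
\Hess H_j=\mathsf L_j+\diag(w_j),\qquad \mathsf L_j\1=0 .
\]
If $H_j$ were invariant under all real vertical shifts, $w_j$ would vanish. Finally, let $\Psi_s(t)=t/(1+st)$ for $t>-1/s$. This function is increasing, $\Psi_s(t)\le t$, and $\Psi_\sigma\circ\Psi_s=\Psi_{s+\sigma}$.

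\begin{prop}[Uniform Hessian bounds]\label{prop:RG}
There are $K\ge1$ and $\eta_0>0$, depending only on $c_*$, such that for $\eta\le\eta_0$, all $j\ge0$ and all $y\in\R^\T$,
\[
|w_j(y)|_\infty\le\tfrac1{20}s_j^{-6},\qquad \Psi_{s_j}(-\Delta/K)\le\mathsf L_j(y)\le-K\Delta .
\]
\end{prop}

For the induction we need a version of these bounds with exponential weights. For $\rho:\T\to\R$ and an operator $A$, write $A^\rho=e^\rho Ae^{-\rho}$.

\begin{defi}\label{def:ell}
Let $K\ge1$. Scale $j$ is \emph{$K$-elliptic} if, for every $y$, we have $\mathsf L_j(y)\le-K\Delta$ and
\[
\langle v,\mathsf L_j(y)^\rho v\rangle\ge\big\langle v,\Psi_{s_j}(-\Delta/K-Ka^2)\,v\big\rangle\qquad\text{for all }v\in\R^\T,
\]
whenever $Ka^2s_j\le1/2$ and $\rho$ is $a$-Lipschitz.
\end{defi}

For a function $g$ on $\R^\T$ which is invariant under $y\mapsto y+\eta\1$, put
\[
\Pi g(y)=g(y)-\frac1\eta\int_0^\eta g(y+\theta\1)\,d\theta .
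\]
We call such a function \emph{charged} if $\Pi g=g$.

\subsection{The first scale}\label{sec:first}

\begin{lemma}\label{lem:first}
There is $K_0\ge1$ such that, for all small $\eta$, scale $0$ is $K_0$-elliptic. Moreover, the functions $g_{0,z}=\Pi\,\partial_zH_0$ satisfy
\[
\sup_y\big|e^{|\cdot-z|}\,\partial g_{0,z}(y)\big|_2\le C\eta^{1/8}.
\]
\end{lemma}

\begin{proof}
Under $\nu_0^y$, the law of $\varphi_x$ given the other heights is proportional to $e^{-U}$ on a translate of $\eta\Z$, with $1\le U''\le1.04$. The corresponding law on $\R$ has variance in $[1/1.04,1]$. Comparing sums with integrals, the discrete law has variance in $[1/2,2]$ for small $\eta$.

View its mean as a function of $y_x$ and of real values of the four neighbours. The derivative in $y_x$ is this variance. The derivative in a neighbour is the covariance of $\varphi_x$ with a function of $\varphi_x$ whose slope lies in $[c_*,1/100]$. It therefore lies in $[c_*/2,1/50]$.

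By convexity and Holley's inequality, $\nu_0^y$ is stochastically increasing in $y$. Couple $\nu_0^y$ and $\nu_0^{y+t\1_{\{z\}}}$ monotonically, compare the conditional means at $x$, and let $t\downarrow0$. This gives $\Gamma_0(x,z)\ge0$ and
\[
\tfrac12\1_{x=z}+\tfrac{c_*}2\sum_{x'\sim x}\Gamma_0(x',z)\ \le\ \Gamma_0(x,z)\ \le\ 2\cdot\1_{x=z}+\tfrac1{50}\sum_{x'\sim x}\Gamma_0(x',z).
\]
Iterating these inequalities, we obtain
\begin{equation}\label{eq:G0}
\Gamma_0(x,z)\le3e^{-2|x-z|}\ \text{ for all }x,z,\qquad \Gamma_0(x,z)\ge c_*/4\ \text{ for }x\sim z .
\end{equation}
By \eqref{eq:tweedie}, $\mathsf L_0$ is the weighted graph Laplacian with conductances $\Gamma_0(x,z)$. So $-\frac{c_*}4\Delta\le\mathsf L_0\le-C\Delta$. If $\rho$ is $a$-Lipschitz with $a\le1$, then
\[
\langle v,\mathsf L_0^\rho v\rangle=\langle v,\mathsf L_0v\rangle-\sum_{x,z}\Gamma_0(x,z)\big(\cosh(\rho_x-\rho_z)-1\big)v_xv_z\ge\langle v,\mathsf L_0v\rangle-Ca^2|v|_2^2 .
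\]
Since $\Psi_1(t)\le t$, ellipticity follows.

For the second claim fix $\theta\in[0,\eta]$ and $x,z\in\T$, and let
\[
\chi(t)=\big[\bar\varphi_0(y+\theta\1+t\1_{\{x\}})-\bar\varphi_0(y+t\1_{\{x\}})\big]_z .
\]
The map $\bar\varphi_0$ is monotone and commutes with the shift by $\eta\1$. Hence $0\le\chi\le\eta$ on $\R$.

Every exponential tilt of $\nu_0^y$ is again of the form $\nu_0^{y'}$. By \eqref{eq:G0}, each height therefore has variance at most $3$ under all tilts, and is uniformly sub-Gaussian about its mean. As $\chi''$ is a difference of third cumulants, $|\chi''|\le C$. Taylor's formula now gives $|\chi'(0)|\le C\sqrt\eta$.

Since $\partial_xg_{0,z}=-\Pi\,\Gamma_0(z,x)$, we conclude that $|\partial_xg_{0,z}|\le\min\{C\sqrt\eta,\,3e^{-2|x-z|}\}$. This is at most $C\eta^{1/8}e^{-3|x-z|/2}$, which proves the claim.
\end{proof}

\subsection{From one scale to the next}\label{sec:step}

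Fix $j$, and write $s=s_j$, $s'=4s$ and $\sigma=3s$. In the next two lemmas we assume that
\begin{equation}\label{eq:ind}
\text{scale $j$ is $K$-elliptic with }K\le2K_0,\qquad E:=\sup_y|w_j(y)|_\infty\le\frac1{20s}.
\end{equation}
The function $e^{-H_{j+1}}$ is the convolution of $e^{-H_j}$ with the Gaussian density of covariance $\sigma I$. For $y'\in\R^\T$ consider the probability measure
\[
\pi(dy)=\pi_j^{y'}(dy)\ \propto\ \exp\Big(-H_j(y)-\frac{|y-y'|_2^2}{2\sigma}\Big)dy,
\]
and put $\mathsf E_jg(y')=\int g\,d\pi_j^{y'}$.

By \eqref{eq:tweedie} and \eqref{eq:ind}, the potential of $\pi$ is uniformly convex with bounded Hessian. For such a measure the Helffer--Sj\"ostrand formula \cite{HS,NS} states that
\begin{equation}\label{eq:HS}
\Cov_\pi(F,G)=\langle\partial F,A^{-1}\partial G\rangle_{L^2(\pi;\R^\T)},\qquad A=\partial^*\partial+\Hess H_j+\sigma^{-1},
\end{equation}
for $F,G\in H^1(\pi)$. Here $\partial^*\partial\ge0$ acts on each component and annihilates constants. Identifying a vector with a constant vector field, we obtain
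\begin{equation}\label{eq:flow}
\partial\,\mathsf E_jg(y')=\sigma^{-1}\Cov_\pi(g,y)=\sigma^{-1}\E_\pi[A^{-1}\partial g],\qquad
\Hess H_{j+1}(y')=\sigma^{-1}-\sigma^{-2}\,\E_\pi A^{-1}.
\end{equation}
We compare $A$ with $\tilde A=A-\diag(w_j)=\partial^*\partial+\mathsf L_j+\sigma^{-1}$.

Suppose that $Ka^2s'\le3/4$ and that $\rho$ is $a$-Lipschitz. Put $M=-\Delta/K-Ka^2$, so that $M\ge-3/(16s)$. By ellipticity, every real vector field $v$ in the domain of $A$ satisfies
\begin{equation}\label{eq:coer}
\langle v,\tilde A^\rho v\rangle\ge\langle v,Bv\rangle,\qquad\text{where }B:=\Psi_s(M)+\sigma^{-1}\ge\frac1s\Big(\frac13-\frac3{13}\Big)\ge\frac1{10s}.
\end{equation}
Using also $E\le1/(20s)$, we get
\begin{equation}\label{eq:res}
\|(\tilde A^\rho)^{-1}\|\le20s,\qquad\|(A^\rho)^{-1}\|\le20s .
\end{equation}

\begin{lemma}[Ellipticity is almost preserved]\label{lem:ell}
Assume \eqref{eq:ind}. There is a constant $C_1$ such that, if $1/K':=1/K-C_1Es^4$ is positive, then scale $j+1$ is $K'$-elliptic.
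\end{lemma}

\begin{proof}
We first show that the symmetric matrix $\tilde{\mathsf L}=\sigma^{-1}-\sigma^{-2}\E_\pi\tilde A^{-1}$ satisfies the required bounds with no loss in $K$. Since $\tilde A\1=\sigma^{-1}\1$, we have $\tilde{\mathsf L}\1=0$.

Let $a$ and $\rho$ be as above, let $v\in\R^\T$, and put $\zeta=(\tilde A^\rho)^{-1}v$. By \eqref{eq:coer} we have $\langle v,\zeta\rangle\ge\langle\zeta,B\zeta\rangle$. Hence
\[
\langle v,\zeta\rangle\le2\langle v,\zeta\rangle-\langle\zeta,B\zeta\rangle\le\langle v,B^{-1}v\rangle .
\]
As $\sigma^{-1}-\sigma^{-2}B^{-1}=\Psi_\sigma(\Psi_s(M))=\Psi_{s'}(M)$, this says that
\begin{equation}\label{eq:tilde}
\langle v,\tilde{\mathsf L}^\rho v\rangle\ge\langle v,\Psi_{s'}(M)v\rangle .
\end{equation}
In the other direction, $\langle v,\tilde A^{-1}v\rangle\ge2\sigma|v|_2^2-\sigma^2\langle v,\tilde Av\rangle$. This gives $\tilde{\mathsf L}\le\E_\pi\mathsf L_j\le-K\Delta$.

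Now let $\mathsf R=\mathsf L_{j+1}(y')-\tilde{\mathsf L}$. This matrix is symmetric and has zero row sums. By \eqref{eq:flow}, its off-diagonal entries are those of $\sigma^{-2}\E_\pi[\tilde A^{-1}\diag(w_j)A^{-1}]$. Define $b>0$ by $Kb^2s'=3/4$, and apply \eqref{eq:res} with $\rho=b|\cdot-z|$. We obtain
\[
|\mathsf R(x,z)|\le CEe^{-b|x-z|},\qquad x\ne z .
\]
Suppose that $Ka^2s'\le1/2$, so that $a\le\sqrt{2/3}\,b$, and let $\rho$ be $a$-Lipschitz. Because the row sums of $\mathsf R$ vanish,
\begin{align*}
|\langle v,\mathsf R^\rho v\rangle|&\le\sum_{x\ne z}|\mathsf R(x,z)|\Big(\tfrac12(v_x-v_z)^2+\big(\cosh(a|x-z|)-1\big)|v_xv_z|\Big)\\
&\le CEs^2\,\langle v,(-\Delta+a^2)v\rangle .
\end{align*}
In the last step we used $\sum_x(v_{x+r}-v_x)^2\le|r|^2\langle v,-\Delta v\rangle$ and $\sum_r|r|^2e^{-(b-a)|r|}\le Cs^2$.

It remains to absorb this error. Suppose $K'a^2s'\le1/2$ and put $M'=-\Delta/K'-K'a^2$. The matrices $M$ and $M'$ commute, their spectra lie in $[-1/(2s'),8]$, and $\Psi_{s'}'\ge(9s')^{-2}$ on this interval. Moreover $M-M'\ge(1/K-1/K')(-\Delta+a^2)$. Therefore
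\[
\Psi_{s'}(M)-\Psi_{s'}(M')\ge(9s')^{-2}\,C_1Es^4\,(-\Delta+a^2).
\]
For large $C_1$ this dominates the error, and \eqref{eq:tilde} gives the lower bound in Definition \ref{def:ell}. The upper bound follows from the case $a=0$ of the error estimate, since $K'-K\ge C_1Es^4$.
\end{proof}

The next lemma is where the dimension matters. Put $\alpha_j=(18K_0s_j)^{-1/2}$, and for $z\in\T$ let
\[
\|g\|_{j,z}=\sup_y\big|e^{\alpha_j|\cdot-z|}\,\partial g(y)\big|_2 .
\]

\begin{lemma}[Charged functions contract]\label{lem:contr}
Assume \eqref{eq:ind}. If $g$ is smooth and charged, then
\[
\|\Pi\,\mathsf E_jg\|_{j+1,z}\le C\sqrt\eta\,\|g\|_{j,z}.
\]
\end{lemma}

\begin{proof}
Normalise so that $\|g\|_{j,z}=1$. Put $G=\mathsf E_jg$ and $\rho=\alpha_j|\cdot-z|$. The function $G$ is again invariant under the shift by $\eta\1$.

The map $\theta\mapsto g(y+\theta\1)$ has period $\eta$ and mean zero. So Cauchy--Schwarz gives
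\[
\sup|g|\le\eta\sup_y|\partial g(y)|_1\le\eta\,|e^{-\rho}|_2\le C\eta\sqrt s ,
\]
where the last bound uses $d=2$. By \eqref{eq:HS} and \eqref{eq:res}, the covariance matrix of $\pi$ has norm at most $20s$. The first expression for $\partial G$ in \eqref{eq:flow} then yields
\[
|\partial G|_2\le\sigma^{-1}(20s)^{1/2}\sup|g|\le C\eta .
\]
Since $K\alpha_j^2s'\le4/9$, we may use \eqref{eq:res} with this $\rho$. The second expression for $\partial G$ yields
\[
|e^\rho\partial G|_2=\sigma^{-1}\big|\E_\pi[(A^\rho)^{-1}e^\rho\partial g]\big|_2\le C .
\]
Finally $\alpha_{j+1}=\alpha_j/2$, and $|e^{\rho/2}\partial G|_2^2\le|\partial G|_2\,|e^\rho\partial G|_2\le C\eta$. Applying $\Pi$ at most doubles the seminorm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:RG}]
Let $U_j=\sum_z\partial_zH_j$ be the derivative of $H_j$ in the direction $\1$. Then $w_j=\partial U_j$. The function $U_j$ is charged, because $H_j$ is periodic in that direction. Differentiating the convolution shows that $U_{j+1}=\mathsf E_jU_j$. Thus
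\[
U_0=\Pi U_0=\sum_zg_{0,z},\qquad U_{j+1}=\Pi\,\mathsf E_jU_j .
\]
Define $g_{j+1,z}=\Pi\,\mathsf E_jg_{j,z}$ and $\eps_j=\max_z\|g_{j,z}\|_{j,z}$. By linearity $U_j=\sum_zg_{j,z}$ for all $j$. Therefore
\begin{equation}\label{eq:Eeps}
E_j:=\sup_y|w_j(y)|_\infty\le\eps_j\sum_ze^{-\alpha_j|z|}\le Cs_j\eps_j .
\end{equation}
By Lemma \ref{lem:first}, $\eps_0\le C\eta^{1/8}$. We claim that for small $\eta$ and all $j$, we have $\eps_j\le s_j^{-7}\eps_0$ and scale $j$ is $K_j$-elliptic, where
\[
\frac1{K_j}=\frac1{K_0}-C_1\sum_{i<j}E_is_i^4 .
\]
This holds for $j=0$. Suppose it holds up to $j$. By \eqref{eq:Eeps}, $E_i\le C\eta^{1/8}s_i^{-6}$ for $i\le j$. If $\eta$ is small, independently of $j$, it follows that $E_j\le s_j^{-6}/20$ and $1/K_{j+1}\ge1/(2K_0)$. In particular \eqref{eq:ind} holds.

Lemma \ref{lem:ell} now shows that scale $j+1$ is $K_{j+1}$-elliptic. Lemma \ref{lem:contr} gives $\eps_{j+1}\le C\sqrt\eta\,\eps_j\le4^{-7}\eps_j$. This proves the claim, and the proposition follows with $K=2K_0$.
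\end{proof}

\subsection{Conclusion of Proposition \ref{prop:static}}\label{sec:concl}

Fix $\eta\le\eta_0$; this defines $\beta_0$. Constants may now also depend on $\beta,\lambda,\Lambda,\vartheta$ and $f$. We prove the proposition for $\mu^n$ with $n$ large compared with $N$, and then let $n\to\infty$.

Sample $\varphi$ from $\mu^n$, and put $y_j=\varphi+B_{s_j}$, where $B$ is an independent standard Brownian motion in $\R^\T$. All fields are taken modulo a common shift in $\eta\Z\1$. Then $\varphi,y_0,y_1,\dots$ is a Markov chain. The law of $\varphi$ given $y_j$ is $\nu_j^{y_j}$, and the law of $y_j$ given $y_{j+1}$ is $\pi_j^{y_{j+1}}$.

For $F\in L^2(\mu^n)$ write $F_j(y_j)=\E[F\mid y_j]$. This is a reverse martingale. It converges to $\E F$, because for any two values of $\varphi$ the laws of $y_j$ approach each other in total variation. By \eqref{eq:HS} and \eqref{eq:res},
\begin{equation}\label{eq:inc}
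\E\big(F_j(y_j)-F_{j+1}(y_{j+1})\big)^2\le20s_j\,\E|\partial F_j(y_j)|_2^2 .
\end{equation}
Put $G_j=(I-s_j\Delta/K)^{-1}$, so that $G_j\ge1/(9s_j)$. Proposition \ref{prop:RG} and \eqref{eq:tweedie} give, for all $y$,
\begin{equation}\label{eq:Gam}
\tfrac12I+Ks_j\Delta\ \le\ \Gamma_j(y)\ \le\ 2G_j .
\end{equation}

Let $v=f_N$ and $Y=\langle v,\varphi\rangle$, so that $Y/\eta$ is the torus version of $Y_N$. We have $\sum_xv_x=0$, and $\E Y=0$ by translation invariance. Also
\[
|v|_1\le C,\qquad|v|_2^2\asymp N^{-2},\qquad\langle v,-\Delta v\rangle\le CN^{-4},\qquad|\hat v(k)|\le CN|k| .
\]
Splitting the Fourier sum at $|k|=1/N$, we get $\langle v,(-\Delta)^{-1}v\rangle\le C$.

\subsubsection{The size of the fluctuations}
By \eqref{eq:Gam}, the variance of $Y$ under $\nu_j^y$ is at most $2K\langle v,(-\Delta)^{-1}v\rangle$ for every $y$. Exponential tilting only changes $y$, so this bounds the second derivative of the log-Laplace transform. Averaging over $y_j$ and letting $j\to\infty$, Fatou's lemma gives
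\begin{equation}\label{eq:subG}
\E e^{t\langle v,\varphi\rangle}\le\exp\big(Kt^2\langle v,(-\Delta)^{-1}v\rangle\big).
\end{equation}
This argument applies to any $v$ with zero sum. For the lower bound, \eqref{eq:Gam} gives
\[
\E Y^2\ge\E\Var(Y\mid y_j)\ge\tfrac12s_j|v|_2^2-Ks_j^2\langle v,-\Delta v\rangle .
\]
The right-hand side is at least $c$ when $s_j$ is comparable to a small multiple of $N^2$. This proves (i) on the torus.

\subsubsection{The contribution of large scales}
We claim that
\begin{equation}\label{eq:large}
\Var\big(\E[Y\mid y_j]\big)\le CNs_j^{-1/2}.
\end{equation}
The gradient of $\E[Y\mid y_i]$ is $\Gamma_iv$. By \eqref{eq:inc}, summed over $i\ge j$, it suffices to show that $\E|\Gamma_iv|_2^2\le CNs_i^{-3/2}$.

Let $P$ be the projection orthogonal to the constants. The component of $\Gamma_iv$ along the constants is negligible, since $|\langle\1,\Gamma_iv\rangle|=s_i|\langle w_i,v\rangle|\le Cs_i^{-5}$. For the other component, note that the law of the matrix $\Gamma_i(y_i)$ is invariant under translations of $\T$. Averaging over the translates of $v$ gives
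\[
\E|P\Gamma_iv|_2^2=n^{-2}\,\E\tr(P\Gamma_i\Theta\Gamma_i),
\]
where $\Theta$ is the Fourier multiplier $|\hat v|^2$.

By \eqref{eq:Gam} we can write $\Gamma_i=G_i^{1/2}ZG_i^{1/2}$ with $0\le Z\le2$. The matrices $P$, $\Theta$ and $G_i$ commute. In Hilbert--Schmidt norms, therefore,
\[
\tr(P\Gamma_i\Theta\Gamma_i)=\tr(PG_i\,Z\,\Theta G_i\,Z)\le4\,\|PG_i\|_{\rm HS}\,\|\Theta G_i\|_{\rm HS}.
\]
The two norms satisfy
\begin{align*}
n^{-2}\|PG_i\|_{\rm HS}^2&\le Cn^{-2}\sum_{k\ne0}(1+s_i|k|^2)^{-2}\le Cs_i^{-1},\\
n^{-2}\|\Theta G_i\|_{\rm HS}^2&\le Cs_i^{-2}\,n^{-2}\sum_{k\ne0}\frac{|\hat v(k)|^4}{|k|^4}\le Cs_i^{-2}N^2\langle v,(-\Delta)^{-1}v\rangle .
\end{align*}
This proves \eqref{eq:large}.

\subsubsection{The contribution of small scales}
Let $F$ be local, and let $\Ee$ now denote the Dirichlet form under $\mu^n$. We claim that
\begin{equation}\label{eq:small}
\E\Var(F\mid y_j)\le Cs_j\,\Ee(F).
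\end{equation}
For $j=0$ this is a standard consequence of weak dependence, which we check in Appendix \ref{app:P}. Since $\partial F_0=\Cov_{\nu_0^y}(F,\varphi)$ and $\Gamma_0\le2$, it follows that $\E|\partial F_0|_2^2\le C\Ee(F)$.

At scale $i$ we have $\mathsf L_i\ge0$, so $A\ge(3s_i)^{-1}-E_i$. As $F_{i+1}=\mathsf E_iF_i$, formula \eqref{eq:flow} gives
\[
\E|\partial F_{i+1}|_2^2\le(1-3s_iE_i)^{-2}\,\E|\partial F_i|_2^2 .
\]
The product of these factors converges by Proposition \ref{prop:RG}. Hence $\E|\partial F_i|_2^2\le C\Ee(F)$ for all $i$. Summing \eqref{eq:inc} over $i<j$ proves \eqref{eq:small}.

Now choose $j$ with $R^2N^2\le s_j<4R^2N^2$, and write
\[
\Cov(Y,F)=\E\Cov(Y,F\mid y_j)+\Cov\big(\E[Y\mid y_j],F\big).
\]
Cauchy--Schwarz, \eqref{eq:subG}, \eqref{eq:large} and \eqref{eq:small} give (ii) on the torus.

\subsubsection{The infinite-volume limit}
By \eqref{eq:subG}, the variable $h(x)-h(0)-\bar u\cdot x$ is sub-Gaussian with variance parameter at most $C|x|$, uniformly in $n$. So the measures $\mu^n$ are tight, and all moments converge along any convergent subsequence. Any limit is a translation-invariant gradient Gibbs measure.

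Under such a limit, $(h(\ell x)-h(0))/\ell\to u\cdot x$ in $L^2$ as $\ell\to\infty$, and the mean energy per edge is finite. Almost every ergodic component is thus a gradient Gibbs measure of slope $u$ with finite specific free energy. By Sheffield's uniqueness theorem the limit is $\mu_u$. For fixed $N$ and $F$, the estimates (i) and (ii) pass to the limit. This completes the proof of Proposition \ref{prop:static}, and hence of Theorem \ref{thm:main}. \qed

\appendix

\section{Proof of Lemma \ref{lem:pert}}\label{app:pert}

Fix $\xi$. In operator norm we have
\[
Q_{\eps\xi}-Q_0=\eps Q'+\eps^2Q''+O(\eps^3),
\]
where $Q'$ and $Q''$ are bounded and self-adjoint, and respectively linear and quadratic in $\xi$. Since $Q_0+Q_{2\eps\xi}=2Q_{\eps\xi}+O(\eps^2)$ and $Q_{2\eps\xi}\ge0$, we have $Q_0\le2Q_{\eps\xi}+C\eps^2$.

For $g\in\Kk$ and $\gamma>0$ let $v_\eps=(\gamma+\eps^{-2}Q_{\eps\xi})^{-1}g$. Then $v_\eps$ is bounded and $\langle v_\eps,Q_{\eps\xi}v_\eps\rangle\le C\eps^2$. Hence
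\begin{equation}\label{eq:A1}
\|Q_0^{1/2}v_\eps\|\le C\eps .
\end{equation}
So every weak limit point of $v_\eps$ as $\eps\downarrow0$ lies in $\ker Q_0$. If the kernel is trivial, $v_\eps$ converges weakly to $0$, and we set $D=0$.

Otherwise, by Proposition \ref{prop:PF}, the kernel is spanned by a unit vector $\omega$. Positivity of $\langle\omega,Q_{\eps\xi}\omega\rangle$ for both signs of $\eps$ gives $\langle\omega,Q'\omega\rangle=0$. Positivity on $\omega+\eps\psi$, with $\psi$ in the domain of $Q_0$, then gives
\[
\langle\psi,Q_0\psi\rangle+2\operatorname{Re}\langle Q'\omega,\psi\rangle+\langle\omega,Q''\omega\rangle\ge0 .
\]
It follows that $Q'\omega=Q_0^{1/2}\zeta$ for a unique $\zeta\perp\omega$, and that $\|\zeta\|^2\le\langle\omega,Q''\omega\rangle$. As $\zeta$ is linear in $\xi$, the formula
\[
\xi\cdot D\xi=\langle\omega,Q''\omega\rangle-\|\zeta\|^2
\]
defines a non-negative definite matrix $D$.

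For $r>0$ put $\psi_r=-(r+Q_0)^{-1}Q'\omega$ and $\zeta_r=r(r+Q_0)^{-1}\zeta$. Then $Q_0\psi_r+Q'\omega=Q_0^{1/2}\zeta_r$. By the spectral theorem, $\zeta_r\to0$ and $\langle\omega,Q'\psi_r\rangle\to-\|\zeta\|^2$ as $r\to0$. Pairing the equation for $v_\eps$ with $\omega+\eps\psi_r$, we get
\[
\langle g,\omega\rangle=\gamma\langle v_\eps,\omega\rangle+\eps^{-1}\langle Q_0^{1/2}v_\eps,\zeta_r\rangle+\langle v_\eps,Q'\psi_r+Q''\omega\rangle+O_r(\eps).
\]
By \eqref{eq:A1}, the second term on the right is $O(\|\zeta_r\|)$. Let $\eps\to0$ along a subsequence on which $v_\eps$ converges weakly to $c\,\omega$, and then let $r\to0$. We obtain $\langle g,\omega\rangle=c\,(\gamma+\xi\cdot D\xi)$.

In both cases, $(\gamma+\eps^{-2}Q_{\eps\xi})^{-1}$ converges weakly to $(\gamma+\xi\cdot D\xi)^{-1}P_0$, where $P_0$ is the projection onto $\ker Q_0$. The functions $x\mapsto(\gamma+x)^{-1}$, $\gamma>0$, span a dense subspace of $C_0([0,\infty))$. So $\chi(\eps^{-2}Q_{\eps\xi})$ converges weakly to $\chi(\xi\cdot D\xi)P_0$ for every $\chi$ in that space. Taking $\chi(x)=e^{-tx}$ gives weak convergence in the lemma. Taking $\chi(x)=e^{-2tx}$ gives convergence of the norms, so the convergence is strong. \qed

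\section{The Poincar\'e inequality at the first scale}\label{app:P}

We prove \eqref{eq:small} for $j=0$. Consider the heat-bath dynamics of $\nu_0^y$, which resamples each height at rate one. By the proof of Lemma \ref{lem:first}, raising one neighbour of $x$ by $t$ increases the conditional law of $\varphi_x$ stochastically, and raises its mean by at most $t/50$. The two laws are therefore at Wasserstein distance at most $t/50$.

It follows that the heat-bath semigroup contracts the $\ell^1$-Lipschitz seminorm at rate $1-4/50$. The semigroup is self-adjoint, and Lipschitz functions are dense in $L^2(\nu_0^y)$, so its spectral gap is at least $1-4/50$; see also \cite{Wu}. Averaging over $y_0$, and using that expected conditional variances increase when we condition on less, we get
\[
\E\Var(F\mid y_0)\le2\sum_x\E\Var\big(F\mid(\varphi_z)_{z\ne x},y_0\big)\le2\sum_x\E\Var\big(F\mid(\varphi_z)_{z\ne x}\big).
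\]

Under $\mu^n$, the conditional law $\mathsf p$ of $h(x)$ is proportional to $e^{-U}$ on $\Z$, where $U$ has second differences at least $4\beta\lambda$. For each $\ell\in\Z$, the side of the edge $\{\ell,\ell+1\}$ that does not contain a fixed mode therefore has mass at most $C\min\{\mathsf p(\ell),\mathsf p(\ell+1)\}$. On the other hand, the properties of $\vartheta$ give
\[
\mathsf p(\ell)\,\vartheta\big(U(\ell+1)-U(\ell)\big)\ge\vartheta(0)\min\{\mathsf p(\ell),\mathsf p(\ell+1)\}.
\]
By Cheeger's inequality, the birth-and-death chain at $x$ has a spectral gap bounded below uniformly in the other heights. Thus the term indexed by $x$ above is at most $C\,\E[a_x|\nabla_xF|^2]$. Summing over $x$ gives the result. \qed

\end{document}
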